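\documentclass[a4paper,11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=24mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}

\newcommand{\C}{\mathrm{C}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Z}{\mathrm{Z}}
\newcommand{\pO}{\mathrm{O}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\ol}{\overline}
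\newcommand{\wh}{\widehat}

\title{Navarro's bound on the number of characters\\ in the principal block}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We prove a conjecture of Navarro: if $N$ is a normal subgroup of a finite group $G$, then the principal $p$-blocks satisfy $k(B_0(G))\le|N|_p\,k(B_0(G/N))$. The case $N=G$ is Brauer's $k(B)$-Conjecture for principal blocks. The proof uses the classification of finite simple groups and the recent proof of Alperin's weight conjecture. For a normal $p$-subgroup we prove a version for arbitrary blocks which needs neither. It rests on a class function built from Gauss sums and contains the $k(GV)$-Theorem.
\end{abstract}

\noindent\textbf{Keywords:} number of characters, principal block, Gauss sums, Brauer's $k(B)$-Conjecture\\
\textbf{AMS classification:} 20C15, 20C20, 20C33

\section{Introduction}

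Let $B$ be a $p$-block of a finite group $G$ with defect group $D$, and let $k(B)$ be the number of its irreducible characters. Brauer conjectured that
\begin{equation}\label{brauer}
k(B)\le|D|.
\end{equation}
For $p$-solvable groups, Nagao~\cite{Nagao} reduced this to the assertion $k(GV)\le|V|$ for a $p'$-group $G$ with a faithful $\FF_pG$-module $V$. His tool was the inequality
\begin{equation}\label{nagao}
k(G)\le k(N)k(G/N)\qquad(N\unlhd G)
\end{equation}
for class numbers. After work of Kn\"orr~\cite{Knorr}, Gow~\cite{Gow}, Robinson--Thompson~\cite{RT} and many others, the proof of this $k(GV)$-Theorem was completed in \cite{GMRS}, using the classification of finite simple groups. For general groups, Sambale~\cite{Sambale} unified a long series of estimates into one bound, a weighted sum of the Cartan invariants of a major subsection. To deduce \eqref{brauer} from it, one has to know those invariants. Malle~\cite{Malle} showed that blocks of quasisimple groups are not minimal counterexamples to \eqref{brauer} when $p\ge5$.

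An obstacle to induction is that \eqref{nagao} fails for blocks. Let $B_0(G)$ denote the principal block. For $p=5$ we have $k(B_0(S_5))=5$, whereas $k(B_0(A_5))k(B_0(S_5/A_5))=4$. Navarro conjectured that the right factor is the $p$-part $|N|_p$. His conjecture is recorded in \cite[Section~4]{Refine}, where special cases are treated. We prove it in general.

\begin{ThmA}
Let $p$ be a prime and let $N$ be a normal subgroup of a finite group $G$. Then
\[\boxed{k(B_0(G))\le|N|_p\,k(B_0(G/N)).}\]
\end{ThmA}

Thus the ratio $k(B_0(G))/|G|_p$ cannot decrease when we pass to a quotient. Comparison with the trivial quotient gives \eqref{brauer} for principal blocks. Equality holds, for instance, if $G=N\times H$ with $N=\operatorname{AGL}(1,p^n)$ and $H$ arbitrary.

The central step concerns normal $p$-subgroups and applies to every block. Recall that $B$ \emph{dominates} a block $\ol B$ of $G/Q$ if $\Irr(\ol B)\subseteq\Irr(B)$.

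\begin{ThmB}
Let $B$ be a $p$-block of a finite group $G$ and let $Q$ be a normal $p$-subgroup of $G$. Then $B$ dominates a block $\ol B$ of $G/Q$ such that
\[\boxed{k(B)\le|Q|\,k(\ol B).}\]
If $B$ is the principal block, then $\ol B$ can be taken to be the principal block.
\end{ThmB}

For central $Q$ this is a familiar consequence of Brauer's second main theorem. In general it contains the $k(GV)$-Theorem. Our proof of Theorem~B uses neither that theorem nor the classification.

Theorem~A does depend on the classification. It also depends on the blockwise Alperin weight conjecture, which states that the number $l(B)$ of irreducible Brauer characters of $B$ equals the number of conjugacy classes of $B$-weights. We take this result from the recent preprint \cite{BAW}. It enters only in Proposition~\ref{abelian}, and it is needed only if $N$ has a non-abelian composition factor with non-trivial abelian Sylow $p$-subgroups. We do not prove \eqref{brauer} for non-principal blocks.

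\section{Proofs}

The idea behind Theorem~B is easiest to see for a $p'$-group $X$ acting faithfully on $V$. Kn\"orr~\cite{Knorr} studied the function $\delta(x)=|V:\C_V(x)|$, and square roots of $\delta$ were used for self-dual modules in \cite{Gow,RT}. For \emph{every} $V$ we construct a combination $f$ of characters, with algebraic integer coefficients, such that $|f|^2=\delta$. A congruence shows that every irreducible character of every subgroup $Y$ occurs in the restriction $f_Y$. This forces $k(Y)\le\langle\delta,1\rangle_Y$, and summing over stabilizers gives $k(XV)\le|V|$. When $p$ divides $|X|$, we use the products $f\psi$, where $\psi$ runs through a single block.

Theorem~A is then proved along a chief series. Chief factors with abelian Sylow $p$-subgroups are reduced to Theorem~B by a fusion argument. The others are handled by counting subsections, which leads to an inequality for simple groups.

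We follow \cite{Navarro}. Let $\CO$ be the localization of the ring of algebraic integers at a maximal ideal containing $p$, and let $\fp$ be its maximal ideal. We write $H_{p'}$ for the set of $p$-regular elements of $H$, and put $l(H):=|\IBr(H)|$ and
\[\kappa(H):=k(B_0(H)).\]
For a central idempotent $e$ of $\CO H$, let $k(H,e)$ and $l(H,e)$ count the irreducible characters and Brauer characters in the blocks belonging to $e$. For a $p$-element $u$, let $e_u$ be the central idempotent of $\CO\C_H(u)$ obtained from $e$ by the Brauer homomorphism. We use the following standard facts, where $L\unlhd H$.
\begin{enumerate}[(F1)]
\item A character $\chi\in\Irr(H)$ lies in $B_0(H)$ if and only if $\sum_{h\in H_{p'}}\chi(h)\ne0$. Moreover, $p\nmid|H_{p'}|$.
\item Every irreducible (Brauer) character of $B_0(L)$ lies under one of $B_0(H)$. In particular $\kappa(L)\le|H:L|\kappa(H)$.
\item At most $l(H_\varphi/L)$ irreducible Brauer characters of $H$ lie over a given $\varphi\in\IBr(L)$.
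\item If $H/L$ is a solvable $p'$-group and $H=L\C_H(P)$ for a Sylow $p$-subgroup $P$, then restriction is a bijection $\Irr(B_0(H))\to\Irr(B_0(L))$ (Alperin~\cite{Alperin}).
\end{enumerate}

Products of Gauss sums like the ones below occur in Kondo's work \cite{Kondo} on $\GL_n(q)$.

\begin{Lem}\label{gauss}
Let $V$ be a finite $\FF_pX$-module and put $\delta(x):=|V:\C_V(x_{p'})|$ for $x\in X$. There is a class function $f$ on $X$ with values in a cyclotomic field such that
\begin{enumerate}[(i)]
\item $|f^\sigma(x)|^2=\delta(x)$ for all $x\in X$ and all Galois automorphisms $\sigma$;
\item for $x\in X_{p'}$ we have $f(x)=1$ if $x\in\C_X(V)$, and $f(x)\in\fp$ otherwise;
\item $\langle f,\chi\rangle$ is an algebraic integer for every $\chi\in\Irr(X)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $n:=|X|_{p'}$, let $\mu\le\ol\FF_p^\times$ be the group of $n$-th roots of unity, and let $\zeta$ be a primitive complex $p$-th root of unity. For $a\in\Irr(\mu)$ let $m\ge1$ be minimal with $a^{p^m}=a$. Define a character $\tilde a$ of $\FF_{p^m}^\times$ by
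\[\tilde a(z):=a(t^{p^m-1}),\qquad\text{where }t\in\ol\FF_p\text{ and }t^n=z.\]
This is independent of $t$, and $\tilde a=1$ only if $a=1$. Consider the Gauss sum
\[g(a):=-\sum_{z\in\FF_{p^m}^\times}\tilde a(z)\zeta^{\operatorname{Tr}(z)}.\]
We have $g(a^p)=g(a)$ and $g(1)=1$. If $a\ne1$, then $|g(a)|^2=p^m$ and $g(a)\equiv0\pmod{1-\zeta}$.

Fix an isomorphism $\mu\cong\Irr(\mu)$. The eigenvalues of $x\in X$ on $V$ then form a multiset $\{a_1,\ldots,a_s\}$ in $\Irr(\mu)$, which is a union of orbits under $a\mapsto a^p$. Let $f(x)$ be the product of the numbers $g(a)$, with one factor for each of these orbits, counted with multiplicity. Then $f(x)=f(x_{p'})$, and (i) and (ii) hold.

We check (iii) one prime at a time. The restriction of $f$ to an elementary subgroup $E$ is inflated from the $p'$-group $E/\pO_p(E)$ and has integral values. By Brauer's induction theorem, $\langle f,\chi\rangle$ is therefore integral at all primes above $p$.

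Now let $\ell\ne p$. Fix any embedding $\ol\QQ\to\ol\QQ_\ell$, and let $R$ be the valuation ring of a sufficiently large finite extension of $\QQ_\ell$. The group $\mu\times\FF_p$ acts freely on the smooth irreducible affine curve
\[\mathcal C:\quad y^p-y=t^n,\quad t\ne0\]
over $\ol\FF_p$. Hence the compactly supported cohomology of $\mathcal C$ is computed by a bounded complex of finitely generated projective $R[\mu\times\FF_p]$-modules \cite[Proposition~3.5]{DL}. Take the summand on which $c\in\FF_p$ acts as $\zeta^c$. Since $H^0_c=0$ and $\FF_p$ acts trivially on $H^2_c$, this summand has cohomology only in degree $1$, both over $R$ and over its residue field. So its cohomology $M$ is a projective $R\mu$-module.

By \cite[Sommes trig., \S4]{Deligne}, the $a$-eigenspace $M_a$ of $M\otimes\QQ$ has dimension $1$ for every $a\in\Irr(\mu)$. The Frobenius endomorphism $F$ maps $M_a$ to $M_{a^p}$, and by the trace formula $F^m$ acts on $M_a$ as $g(a)$. As $R\mu$ is a product of local rings, $M$ is free of rank one. Choose a generator $v$ of $M$ and a generator $\eta$ of $\mu$, and write $Fv=\Gamma(\eta)v$ with a polynomial $\Gamma$ over $R$. The components $v_a\in M_a$ of $v$ satisfy $Fv_a=\Gamma(a^p(\eta))v_{a^p}$. Consequently
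\[g(a)=\prod_{i=1}^m\Gamma\bigl(a^{p^i}(\eta)\bigr)\qquad\text{and}\qquad f(x)=\prod_{j=1}^s\Gamma\bigl(a_j(\eta)\bigr).\]
So $f(x)$ is a symmetric polynomial over $R$ in Brauer lifts of the eigenvalues of $x$. The elementary symmetric functions of such lifts are generalized characters \cite[Theorem~1]{Green}. Hence $\langle f,\chi\rangle\in R$.
\end{proof}

In the next lemma, ``$\mid\lambda$'' means that only characters lying over $\lambda$ are counted. For Brauer characters, $\lambda$ is first restricted to $Z_{p'}$.

\begin{Lem}\label{sections}
Let $Z\le\Z(H)$, let $\lambda\in\Irr(Z)$ and let $e$ be a central idempotent of $\CO H$. Let $U$ be a set of $p$-elements of $H$ representing the classes of $p$-elements of $H/Z$, and put $C_u/Z:=\C_{H/Z}(uZ)$. Then $C_u/\C_H(u)$ is a $p$-group and
\[k(H,e\mid\lambda)\le\sum_{u\in U}l(C_u,e_u\mid\lambda),\]
with equality if $Z=1$.
\end{Lem}
\begin{proof}
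The map $h\mapsto[u,h]$ embeds $C_u/\C_H(u)$ in $\pO_p(Z)$. In particular $e_u$ is $C_u$-invariant. Let $\xi$ be a linear combination of the characters counted on the left. Then $\xi$ is determined by the functions $\xi_u(s):=\xi(us)$ on $\C_H(u)_{p'}$, for $u\in U$.

By Brauer's second main theorem, $\xi_u$ is a combination of the irreducible Brauer characters of $\C_H(u)$ that belong to $e_u$ and lie over $\lambda$. The group $C_u$ permutes these, and it multiplies $\xi_u$ by a linear character that does not depend on $\xi$. So the dimension of the space of all $\xi_u$ is at most the number of orbits. This number is $l(C_u,e_u\mid\lambda)$ by Green's theorem \cite[Theorem~8.11]{Navarro}. The equality for $Z=1$ is Brauer's formula \cite[Theorem~5.12]{Navarro}.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Domination is transitive, so by induction we may assume that $Q=V$ is elementary abelian. Let $X:=G/V$ and $K:=\C_G(V)/V$. The block idempotent $e$ of $B$ lies in $\CO\C_G(V)$, where it is the sum of one $G$-orbit of block idempotents. Since $V$ is central in $\C_G(V)$, its image $\ol e$ is the sum of one $X$-orbit of block idempotents of $\CO K$.

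\medskip\noindent\textbf{Step 1:} \emph{We have $k(B)\le\sum_\lambda k(X_\lambda,\ol e)$, where $\lambda$ runs through representatives of the $X$-orbits on $\Irr(V)$.}

By Clifford theory, $k(B)=\sum_\lambda k(G_\lambda,e\mid\lambda)$. Apply Lemma~\ref{sections} to $H=G_\lambda/\ker\lambda$ and $Z=V/\ker\lambda$. The idempotent $e$ is supported on $p$-regular elements, and the $p$-regular elements of $C_u$ centralize $u$. Hence $e_u$ maps to $\ol e_{uZ}$. As $Z$ is a $p$-group,
\[k(G_\lambda,e\mid\lambda)\le\sum_{u\in U}l(\C_{X_\lambda}(uZ),\ol e_{uZ})=k(X_\lambda,\ol e).\]

\noindent\textbf{Step 2:} \emph{There are a dominated block $\ol B$ and a linear combination $\Psi$ of $\Irr(\ol B)$ with the following properties. The function $\Psi$ has values in $\CO$ and vanishes outside $X_{p'}$, and the element $z_0:=\sum_{x\in K}\Psi(x)x^{-1}$ has non-zero image under the central character modulo $\fp$ of every block of $K$ in $\ol e$.}

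If $B$ is principal, then $\ol e$ is the principal block idempotent of $K$. By (F1) we can take $\ol B=B_0(X)$ and let $\Psi$ be the indicator function of $X_{p'}$.

In general, write the idempotent of each dominated block as $\sum_{x\in X}\Psi(x)x^{-1}$. These idempotents add up to $\ol e\in\CO K$, and hence so do the corresponding elements $z_0$. Given a block of $K$ in $\ol e$, one of the $z_0$ therefore has non-zero image under its central character. Since $z_0$ is $X$-invariant, the same $z_0$ works for all blocks in $\ol e$.

\medskip\noindent\textbf{Step 3:} \emph{Conclusion.}

Let $f$ be as in Lemma~\ref{gauss}. Let $K\le Y\le X$ and let $\theta\in\Irr(Y)$ belong to $\ol e$. The element $z:=\sum_{y\in Y}f(y)\Psi(y)y^{-1}$ of $\Z(\CO Y)$ is congruent to $z_0$ modulo $\fp$. Hence
\[\frac{|Y|}{\theta(1)}\langle f\Psi,\theta\rangle_Y=\omega_\theta(z)\not\equiv0\pmod\fp.\]
So there is some $\psi\in\Irr(\ol B)$ for which the algebraic integer $c:=\langle f\psi,\theta\rangle_Y$ is non-zero.

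Let $\CG$ be the Galois group of a cyclotomic field containing all the values involved. The inequality of arithmetic and geometric means gives $\sum_{\sigma\in\CG}|c^\sigma|^2\ge|\CG|$. Summing over $\theta$ and using Parseval's identity, we obtain
\[k(Y,\ol e)\le\frac1{|Y|}\sum_{y\in Y}\delta(y)w(y),\qquad\text{where }w(y):=\frac1{|\CG|}\sum_{\sigma\in\CG}\sum_{\psi\in\Irr(\ol B)}|\psi^\sigma(y)|^2.\]
An element $x\in X$ fixes exactly $|\C_V(x)|$ characters of $V$, and $|\C_V(x)|\delta(x)\le|V|$. By Step~1,
\[k(B)\le\frac1{|X|}\sum_{\lambda\in\Irr(V)}\sum_{x\in X_\lambda}\delta(x)w(x)\le\frac{|V|}{|X|}\sum_{x\in X}w(x)=|V|\,k(\ol B).\qedhere\]
\end{proof}

If Theorem~A holds for $M\unlhd G$ and for $N/M\unlhd G/M$, then it holds for $N\unlhd G$. Moreover, $\kappa(G)=\kappa(G/M)$ if $M$ is a $p'$-group. So Theorem~B implies Theorem~A for all $p$-solvable $N$.

\begin{Prop}\label{abelian}
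Theorem~A holds if $N$ has abelian Sylow $p$-subgroups.
\end{Prop}
\begin{proof}
Let $\mathcal F$ be the fusion system of $G$ on a Sylow $p$-subgroup $P$. The number of classes of weights of a principal block depends only on the fusion system. Indeed, it is the total number of characters of defect zero of the groups $\Out_{\mathcal F}(R)$, where $R$ runs through the classes of centric subgroups \cite[Section~IV.5]{AKO}. By \cite{BAW}, the number $l(B_0(G))$ therefore depends only on $\mathcal F$.

Now $\kappa(G)=\sum_ul(B_0(\C_G(u)))$, where $u\in P$ runs through fully centralized representatives of the classes of $p$-elements. The fusion system of $\C_G(u)$ is $\C_{\mathcal F}(u)$. Hence $\kappa(G)$ also depends only on $\mathcal F$.

The subgroup $Q:=P\cap N$ is abelian and strongly closed, so it is normal in $\mathcal F$ \cite[Corollary~I.4.7]{AKO}. Thus $\kappa(G)=\kappa(\N_G(Q))$. The group $\N_N(Q)$ is $p$-solvable, and $\N_G(Q)/\N_N(Q)\cong G/N$ by the Frattini argument. The claim follows from the $p$-solvable case.
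\end{proof}

For the remaining chief factors we have to control the permutation action on the simple factors.

\begin{Lem}\label{wreath}
Let $O$ be a finite solvable group acting on a finite set $\Delta$, and let $Y\le O\wr S_n$. If $\theta$ runs through representatives of the $Y$-orbits on $\Delta^n$, then
\[\sum_\theta l(Y_\theta)\le\bigl(|O|_{p'}\max\{|\Delta|,4\}\bigr)^n.\]
\end{Lem}
\begin{proof}
A permutation group of degree $m$ has at most $2^{m-1}$ conjugacy classes \cite{LP}. By \eqref{nagao}, a subgroup of $S_n$ with at least $t$ orbits has at most $2^{n-t}$ classes. Let $t$ be the number of orbits of $Y_\theta$ on $\{1,\ldots,n\}$. Hall's theorem gives $l(Y_\theta\cap O^n)\le|O|_{p'}^n$. By (F3) we get $l(Y_\theta)\le|O|_{p'}^n2^{n-t}$.

Let $c(y)$ be the number of cycles of $y$ on $\{1,\ldots,n\}$. The elements of $Y_\theta$ have $t$ fixed points on average, so the average of $c(y)$ over $Y_\theta$ is at most $(n+t)/2$. By convexity, the average of $4^{n-c(y)}$ over $Y_\theta$ is at least $2^{n-t}$. Since $y$ fixes at most $|\Delta|^{c(y)}$ points of $\Delta^n$, we conclude that
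\[\sum_\theta l(Y_\theta)\le\frac{|O|_{p'}^n}{|Y|}\sum_{y\in Y}|\Delta|^{c(y)}4^{n-c(y)}.\qedhere\]
\end{proof}

\begin{Def}
Let $S$ be a non-abelian simple group with Sylow $p$-subgroup $Q$. A subgroup $\wh S$ with $S\le\wh S\unlhd\Aut(S)$ is \emph{admissible} if $\wh S/S$ is a $p'$-group and $\wh S=S\C_{\wh S}(Q)$. We call $S$ \emph{good} if, for some admissible $\wh S$, the number $o:=|\Aut(S):\wh S|_{p'}$ satisfies
\begin{equation}\label{good}
o\cdot\max\{\kappa(S),4\}\le|S|_p.
\end{equation}
\end{Def}

\begin{Prop}\label{reduction}
Theorem~A holds if $N\cong S^n$ for a good simple group $S$.
\end{Prop}
\begin{proof}
Choose $\wh S$ as in \eqref{good}. The group $O:=\Aut(S)/\wh S$ is solvable by Schreier's conjecture. Let $\rho\colon G\to\Aut(S)\wr S_n$ be the conjugation map and let $K:=\rho^{-1}(\wh S^n)$. Put $X:=G/N$, $L:=K/N$ and $\Delta:=\Irr(B_0(S))$. By (F4), each $\theta\in\Delta^n=\Irr(B_0(N))$ has a unique extension $\wh\theta$ in $B_0(\wh S^n)$. We regard $\wh\theta$ as a $G_\theta$-invariant character of $K$. The group $X/L$ embeds in $O\wr S_n$, compatibly with the action on $\Delta^n$.

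\medskip\noindent\textbf{Step 1:} \emph{Every $\chi\in\Irr(B_0(K))$ has the form $\wh\theta\beta$ with $\theta\in\Delta^n$ and $\beta\in\Irr(B_0(L))$.}

By Gallagher's theorem, $\chi=\wh\theta\beta$ with $\beta\in\Irr(L)$. For a coset $x\in\wh S^n/N$, let $s(x)$ be the sum of the values of $\wh\theta$ on the $p$-regular elements of $x$. If $1\ne\tau\in\Irr(\wh S^n/N)$, then $\wh\theta\tau$ is irreducible and lies outside the principal block. So $\sum_xs(x)\tau(x)=0$ by (F1), and $s$ is constant.

An element $g\in K$ is $p$-regular if and only if both $\rho(g)$ and $gN$ are. Hence $\sum_{g\in K_{p'}}\chi(g)=s\sum_{x\in L_{p'}}\beta(x)$. By (F1), $\beta$ lies in $B_0(L)$.

\medskip\noindent\textbf{Step 2:} \emph{Counting the characters over $\theta$.}

There is a finite central extension $\widetilde G$ of $G_\theta$, with kernel $Z$, such that $K$ lifts to a normal subgroup of $\widetilde G$ and $\wh\theta$ extends to a character $\widetilde\theta$ of $\widetilde G$ \cite[Theorem~5.6]{Navarro2}. Let $\widetilde\theta$ lie over $\lambda^{-1}\in\Irr(Z)$, and put $H:=\widetilde G/N$. Then $H/Z=X_\theta$ and $Z\times L\unlhd H$. Let $e$ be the principal block idempotent of $L$.

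By the Clifford correspondence, Gallagher's theorem and Step~1, at most $k(H,e\mid\lambda)$ characters of $B_0(G)$ lie over $\theta$. For a $p$-element $u\in H$, the third main theorem applied to $L\langle u\rangle$ shows that $e_u$ is the principal block idempotent of $\C_L(u)=\C_L(uZ)$. We apply Lemma~\ref{sections}, and then (F3) to $Z\times\C_L(u)\unlhd C_u$. Summing over the orbits of $\theta$ gives
\[\kappa(G)\le\sum_{(\theta,u,\varphi)}l\bigl(\C_{X_\theta}(u)_\varphi/\C_L(u)\bigr).\]
Here we sum over the $X$-orbits of triples consisting of $\theta\in\Delta^n$, a $p$-element $u\in X_\theta$ and $\varphi\in\IBr(B_0(\C_L(u)))$.

\medskip\noindent\textbf{Step 3:} \emph{Changing the order of summation.}

Fix $(u,\varphi)$ and put $Y:=\C_X(u)_\varphi/\C_L(u)\le O\wr S_n$. By Lemma~\ref{wreath} and \eqref{good}, the triples belonging to the orbit of $(u,\varphi)$ contribute at most $|S|_p^n=|N|_p$. By (F2), the number of $X$-orbits of pairs $(u,\varphi)$ is at most $\sum_ul(B_0(\C_X(u)))=\kappa(X)$.
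\end{proof}

It remains to show that simple groups with non-abelian Sylow $p$-subgroups are good. We need three more lemmas. The first concerns generating functions of the kind used by Olsson~\cite{Olsson} and Malle~\cite{Malle}. Let $P(x):=\prod_{j\ge1}(1-x^j)^{-1}$, and let $k(b,w)$ be the coefficient of $x^w$ in $P(x)^b$. For a power $a\ge3$ of $p$ and a divisor $e$ of $p-1$, define
\[R(x)=\sum_wR_wx^w:=P(x)^{(a-1)/e}\prod_{i\ge1}P(x^{p^i})^{(a-a/p)/e},\qquad\sum_wK_wx^w:=P(x)^eR(x).\]

\begin{Lem}\label{series}
We have $K_w\le a^w$. If $e\ge2$, then $R_w\le\bigl(\frac{a+1}2\bigr)^w$.
\end{Lem}
\begin{proof}
We have $(1-bx)^{-1}=\prod_j(1-x^j)^{-M(b,j)}$, where $M(b,j)$ counts the Lyndon words of length $j$ on $b$ letters. Here $M(b,1)=b$, and the words $\alpha^i\beta^{j-i}$ with $\alpha<\beta$ show that $M(b,j)\ge(j-1)\binom b2$.

Let $p^v$ be the $p$-part of $j$. The exponent of $(1-x^j)^{-1}$ in $P^eR$ is at most $a+v(a-a/p)\le M(a,j)$. If $e\ge2$, then $p$ is odd. In this case put $b:=(a+1)/2$. The exponent in $R$ is then at most $(b-1)(1+v)\le M(b,j)$.
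\end{proof}

For the next two lemmas, let $S$ be a simple group of Lie type over $\FF_q$ in characteristic $\ell\ne p$, other than a Suzuki or Ree group. From now until the proof of Theorem~A, $G=\mathbf G^F$ denotes the corresponding group of adjoint type. Let $r$ be the rank of $\mathbf G$, let $W$ be its Weyl group, and put $d:=|G:S|_p$.

\begin{Lem}\label{out}
There is an admissible $\wh S$ such that $\wh S/S$ contains $\pO_{p'}(G/S)$ and the following hold.
\begin{enumerate}[(i)]
\item If $S$ is not of untwisted type $D_4$, then $o\le p-1$. In type $D_4$ we have $o\le3$ for $p=2$ and $o\le2$ for $p=3$.
\item If $p$ is odd and $S$ has type $E_8$, ${}^3D_4$, or $G_2$ with $\ell\ne3$, then $o\le(p-1)/2$.
\end{enumerate}
\end{Lem}
\begin{proof}
A Sylow $p$-subgroup $Q$ of $G$ normalizes an $F$-stable maximal torus $\mathbf T$ \cite[II.5.19]{SS}. Put $T:=\mathbf T^F$. Then $G=ST$ and $T_{p'}=\C_{T_{p'}}(Q)[T_{p'},Q]\le S\C_G(Q)$.

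We may take $\mathbf T$ to be the torus of a pinning, and $F$ to be a standard Frobenius map twisted by an element of the Tits group. Let $F_\ell$ be the split Frobenius map over $\FF_\ell$ and let $\omega$ be the Chevalley involution. Both fix the Tits group elementwise, and they commute with $F$ and with each other. The automorphism $F_\ell^j\omega^i$ of $G$ acts trivially on $\N_G(\mathbf T)/T$, and it raises the elements of $T$ to the power $k=(-1)^i\ell^j$.

Suppose that $k\equiv1\pmod p$, and let $\alpha$ be the $p'$-part of this automorphism. Then $\alpha$ centralizes $\pO_p(T)$ and $QT/T$, and hence also the $p$-group $QT/T_{p'}$. By Sylow's theorem, some element of $\alpha T_{p'}$ normalizes $Q$, and it then centralizes $Q$.

Let $E\le\Out(S)$ be generated by $G/S$ and all these $\alpha$. We use the description of $\Phi:=\Out(S)/(G/S)$ in \cite[Section~2.5]{GLS}. The images of $F_\ell$ and $\omega$ generate a central subgroup $\Phi_1$ of $\Phi$, so $E\unlhd\Out(S)$. Moreover, $\pO_p(G/S)$ is a central Sylow subgroup of $E$. Therefore $\wh S/S:=\pO_{p'}(E)$ defines an admissible subgroup.

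The $p'$-part of the index of $E/(G/S)$ in $\Phi_1$ divides $p-1$. If $p$ is odd and $-1\in W$, then it divides $(p-1)/2$, because $\omega$ then lies in $G$. Finally, $\Phi_1=\Phi$ with the following exceptions. The index is $6$ in type $D_4$. It is $2$ for $D_n$ with $n>4$ even, for $B_2$ and $F_4$ with $\ell=2$, and for $G_2$ with $\ell=3$. In all these types $-1\in W$, and the claims follow.
\end{proof}

By (F2) and (F4) we now have $\kappa(S)\le d\kappa(G)$. So the inequality $o\kappa(S)\le|S|_p$ follows from
\begin{equation}\label{adj}
od^2\kappa(G)\le|G|_p.
\end{equation}
The dual group $G^*$ is of simply connected type, so its semisimple elements have connected centralizers. By Brou\'e--Michel~\cite{BM} and Jordan decomposition,
\begin{equation}\label{lusztig}
\kappa(G)\le\sum_tu(t).
\end{equation}
Here $t$ runs through the classes of $p$-elements of $G^*$, and $u(t)$ is the number of unipotent characters of $\C_{G^*}(t)$. Let $\nu$ be the number of these classes.

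Write $|G|=|G|_\ell\prod_{i=1}^r(q^{d_i}-\epsilon_i)$, where the $d_i$ are the degrees of $W$. Let $\zeta\in\mathbb Z_p$ be the root of unity congruent to $q$ modulo $p$, or modulo $4$ if $p=2$. Let $a$ be the $p$-part of $q-\zeta$, and put $I:=\{i:\epsilon_i=\zeta^{d_i}\}$.

\begin{Lem}\label{classes}
Let $y:=p^{1/(p-1)}$. Then
\[\frac{\nu}{|G|_p}\le\rho:=\prod_{i\in I}h(d_i),\qquad\text{where }h(m):=\frac{1+(m-1)y/a}{m\cdot m_p}.\]
\end{Lem}
\begin{proof}
The classes in question correspond to the $F$-stable $W$-orbits of $p$-elements in a maximal torus. If $\phi$ is the graph automorphism induced by $F$, it follows that
\begin{equation}\label{nu}
\nu=\frac1{|W|}\sum_{w\in W}\det(q-w\phi)_p.
\end{equation}
An eigenvalue $\xi$ of $w\phi$ contributes $a$ to this $p$-part if $\xi=\zeta$. It contributes at most $y$ if $\xi/\zeta\ne1$ has $p$-power order, and $1$ otherwise. Let $j(w)$ be the multiplicity of $\zeta$. The Pianzola--Weiss identity for reflection cosets \cite[Chapters~10 and~12]{LT} states that
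\[\frac1{|W|}\sum_{w\in W}x^{j(w)}=\prod_{i\in I}\frac{x+d_i-1}{d_i}.\]
If $s$ bounds the number of eigenvalues of the first two kinds for all $w$, we obtain
\[\nu\le y^{s-|I|}\prod_{i\in I}\frac{a+(d_i-1)y}{d_i}.\]

The factor $q^{d_i}-\epsilon_i$ has $p$-part $a(d_i)_p$ for $i\in I$. Suppose that $p$ is odd and prime to the order of $\phi$, or that $p=2$ and the type is ${}^3D_4$. Then the $p'$-part of $w\phi$ lies in $W\phi$, and we can take $s=|I|$. In all other cases we take $s=r$, and the factors with $i\notin I$ contribute exactly $y^{r-|I|}$ to $|G|_p$.
\end{proof}

We use Lusztig's classification of unipotent characters \cite[Sections~13.8 and~13.9]{Carter}. Their number is multiplicative over the $F$-orbits of simple factors. In type $A_{n-1}$ it is the number of partitions of $n$, which is at most $(3/2)^n$. For
\[B_2,\ B_3,\ D_4,\ D_5,\ G_2,\ F_4,\ E_6,\ E_7,\ E_8\]
it is at most $6$, $12$, $14$, $20$, $10$, $37$, $30$, $76$, $166$, respectively. In semisimple rank $s$ it is at most $(5/2)^s$ if there is no factor $G_2$, and at most $2^s$ in the simply laced case. Recall also that $G^*$ has at most $r+1$ isolated semisimple classes, described by the nodes of the extended Dynkin diagram. All other centralizers have semisimple rank less than $r$.

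\begin{Prop}\label{simple}
Every finite simple group $S$ with non-abelian Sylow $p$-subgroups is good.
\end{Prop}
\begin{proof}
In Cases 1--3 we take $\wh S=S$. In Cases 4--7 the group $S$ and the subgroup $\wh S$ are as in Lemma~\ref{out}. We verify only $o\kappa(S)\le|S|_p$. The inequality $4o\le|S|_p$ follows in Case~3 because the bounds used there for $\kappa(S)$ are at least $4$, and in all other cases from $|S|_p\ge p^3$. Dihedral Sylow $2$-subgroups occur below only with $o=1$. They are covered by Brauer's formula $\kappa(S)=|S|_2/4+3$ \cite{Brauer}.

\medskip\noindent\textbf{Case 1:} $S$ is sporadic or the Tits group.

By \cite{Atlas}, we have $k(S)|\Out(S)|_{p'}\le|S|_p$ unless $|S|_p=27$ and $S$ is one of $M_{12}$, $J_2$, $He$, ${}^2F_4(2)'$, $Ru$, $J_4$. For these groups the character tables give $\kappa(S)=11,13,13,13,14,14$, and $o=2,2,2,2,1,1$, respectively.

\medskip\noindent\textbf{Case 2:} $S=A_n$ with $n\ge7$.

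Let $w:=\lfloor n/p\rfloor\ge p$. Then $\kappa(S)\le2\kappa(S_n)=2k(p,w)$ by \cite{Olsson}.

If $p$ is odd, then $o=2$ and $|S|_p=p^w(w!)_p$. Lemma~\ref{series} gives $k(p,w)\le p^w$, which suffices unless $p=3$ and $w\le5$. There we use $k(3,4)=51$ and $k(3,5)=108$, and $k(A_n)\le31$ for $w=3$.

If $p=2$, then $o=1$ and $|S|_2=2^{w-1}(w!)_2$. For $w\ge8$ we use $k(2,w)\le2^wP(1/2)^2<12\cdot2^w$. For $w=4,5,6,7$ we have $k(2,w)=20,36,65,110$. The Sylow $2$-subgroups of $A_7$ are dihedral.

\medskip\noindent\textbf{Case 3:} $S$ is of Lie type over $\FF_q$ with $q=p^f$.

The groups ${}^2B_2(q)$, ${}^2G_2(q)$, ${}^2F_4(q)$ have $q+3$, $q+8$, $q^2+4q+17$ classes, Sylow subgroups of order $q^2$, $q^3$, $q^{12}$, and $o\le f$. For $\operatorname{PSp}_4(q)$ with $q\ge3$ we have $ok(S)\le2f(q^2+5q+10)\le q^4$.

Let $S=\PSL_3^\epsilon(q)$, where $\epsilon=-1$ denotes the unitary group. We discard the Steinberg character. If $3\nmid q-\epsilon$, then $\kappa(S)\le q^2+q+1$ and $o=(2f)_{p'}\le q-1$. Otherwise $q\ge4$, $\kappa(S)\le(q^2+q+9)/3$ and $o=3(2f)_{p'}\le3q/2$. In both cases $o\kappa(S)\le q^3$.

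Let $S=\PSL_4^\epsilon(q)$, so that $|S|_p=q^6$. If $q\le3$, then $k(S)\le29$ by \cite{Atlas}. If $q\ge4$, then $k(S)\le8.26q^3$ by \cite{FG}. These bounds suffice, since $o\le f$ for $p=2$ and $o\le8f$ in general.

For all other types we have $k(S)\le27.2q^r$ by \cite[Theorem~1.1]{FG}. Write $|S|_p=q^{r+s}$. Then $s\ge6$, except that $s=4$ for $G_2(q)$, where $q\ge3$. The orders of the outer automorphism groups give $27.2\,|\Out(S)|_{p'}\le q^s$.

\medskip\noindent\textbf{Case 4:} $S=\PSL_n^\epsilon(q)$ with $a:=(q-\epsilon)_p\ge3$.

Here $n\ge p$, $d=\gcd(n,a)$ and $|S|_p=a^{n-1}(n!)_p/d$. For $p=2$ this case includes all groups $\PSL_2(q)$ with $q$ odd.

The principal block of $\GL_n^\epsilon(q)$ lies in the union $\mathcal E$ of the Lusztig series of $p$-elements. The set $\mathcal E$ is parametrized by the partition-valued functions of total size $n$ on the $p$-power roots of unity that are invariant under $x\mapsto x^{\epsilon q}$. So $|\mathcal E|=K_n$, with $e=1$. The $a$ linear characters of $p$-power order act on these functions by translation. The order $s(\chi)$ of the stabilizer of $\chi\in\mathcal E$ divides $d$. If $d>1$, then exactly $K_{n/p}$ characters have $s(\chi)>1$.

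Let $G_0$ be the subgroup of index $a$ in $\GL_n^\epsilon(q)$ that contains $\operatorname{SL}_n^\epsilon(q)$. Its image in $G$ is the preimage of $\pO_{p'}(G/S)$. By (F2), (F4) and Clifford theory for a cyclic quotient,
\[\kappa(S)\le\kappa(G_0)\le\frac1a\sum_{\chi\in\mathcal E}s(\chi)^2\le\frac{K_n+(d^2-1)a^{n/p}}a.\]

Suppose that $n>p$. Then $|S|_p\ge pa^{n-1}$. If $d>1$, then $n\ge2p$, and so $(d^2-1)a^{n/p-n}\le a^{4-2p}\le1/(p-1)$. Thus in any case $(p-1)\kappa(S)\le pa^{n-1}$ by Lemma~\ref{series}.

Suppose that $n=p$. If $p=2$, then the Sylow subgroups are dihedral. For odd $p$ we have $K_p\le k(a,p)+a$, so it suffices to show
\[(p-1)\bigl(k(a,p)+p^2a\bigr)\le a^p.\]
The left side is a polynomial in $a$ of degree $p$ with non-negative coefficients, so we may take $a$ minimal. For $p=3$ the Sylow subgroups are non-abelian only if $a\ge9$, and $k(9,3)=255$. For $p=5$ we have $k(5,5)=506$. For $p\ge7$ we use $k(p,p)\le(3P(1/3))^p<5.36^p$.

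\medskip\noindent\textbf{Case 5:} $S$ is any other classical group and $p\nmid2q$.

Let $H$ be the corresponding group $\GL_n^\epsilon(q)$, $\operatorname{Sp}_{2n}(q)$ or $\operatorname{SO}_n^\epsilon(q)$, taken to be the fixed points of a connected group. Then $\kappa(S)=\kappa(H)$ by Lemma~\ref{out} and (F4). In type $A$, let $e$ be the order of $\epsilon q$ modulo $p$. In the other types, let $e$ be twice the order of $q^2$ modulo $p$. Then $2\le e\mid p-1$, and $|S|_p=a^w(w!)_p$ with $w=|I|\ge p$.

We count with the formula $\kappa(H)=\sum_ul(B_0(\C_H(u)))$. The eigenvalues $\ne1$ of a $p$-element $u$ fall into orbits under $x\mapsto x^{\epsilon q}$ in type $A$, and under $x\mapsto x^q$ and inversion otherwise. There are $(a-1)/e$ possible orbits of length $e$, and $(a-a/p)/e$ of length $ep^i$ for each $i\ge1$. An orbit of length $ep^i$ occurring with multiplicity $m$ contributes a general linear or unitary factor of dimension $m$ to $\C_H(u)$. The fixed space contributes a classical factor of weight $w_0=w-\sum mp^i$.

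In these groups the unipotent characters form a basic set for the unipotent blocks \cite{Geck}. Those in the principal block correspond to the irreducible characters of the relative Weyl group \cite{BMM,CE}. This is $S_m$ for the factors of the first kind. For the fixed space it is $C_e\wr S_{w_0}$ or, in type $D$, possibly its subgroup $G(e,2,w_0)$.

The group $C_e\wr S_{w_0}$ has $k(e,w_0)$ characters. For $w_0\ge1$, the subgroup $G(e,2,w_0)$ has $(k(e,w_0)+3c)/2$ characters, where $c=k(e/2,w_0/2)$ for even $w_0$ and $c=0$ otherwise. Since $k(e,w_0)\ge2k(e/2,w_0)+c^2\ge3c$, this is at most $k(e,w_0)$.

The eigenvalues determine the class of $u$, except that in type $D$ there are two classes when the fixed space is zero. Hence, by Lemma~\ref{series},
\[\kappa(H)\le K_w+R_w\le a^w\bigl(1+(2/3)^p\bigr)\le\frac{pa^w}{p-1}\le\frac{|S|_p}{p-1}.\]
Type $D_4$ occurs only for $p=3$, so $o\le p-1$ throughout.

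\medskip\noindent\textbf{Case 6:} $p=2$, $q$ is odd, and $S$ is neither a Ree group nor in Case~4.

We prove \eqref{adj} by means of \eqref{lusztig} and Lemma~\ref{classes}. Since $y/a\le1/2$, we have $h\le1$ and
\[h(2)\le\tfrac38,\qquad h(4)\le\tfrac5{32},\qquad h(8)\le\tfrac9{128},\qquad h(12)\le\tfrac{13}{96},\]
and $h(m)\le\frac7{24}$ for all even $m\ge6$. In type $A^\epsilon$ we have $q\equiv-\epsilon\pmod4$, so $I$ corresponds to the even degrees.

In the following table, the coefficient of $\nu$ bounds $u(t)$ for non-isolated $t$, and the constant term accounts for the isolated classes. Each row implies \eqref{adj}.
\[\begin{array}{l|c|c|c|c}
\text{type}&\rho\le&od^2\le&\kappa(G)\le&|G|_2\ge\\\hline
A_2^\epsilon&3/8&1&2\nu+1&2^4\\
A_3^\epsilon&15/256&4&4\nu+2&2^8\\
A_4^\epsilon&15/256&1&7\nu&\\
A_5^\epsilon&0.0171&4&(3/2)^6\nu&\\
A_6^\epsilon&0.0171&1&(3/2)^7\nu&\\
B_2&15/256&4&2\nu+10&2^7\\
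B_3,\ C_3&0.0171&4&12\nu&\\
B_4,\ C_4&0.0013&4&(5/2)^4\nu&\\
{}^2D_4&0.0171&4&8\nu+40&2^{11}\\
D_5^\epsilon&0.0013&16&2^5\nu&\\
G_2,\ {}^3D_4&7/64&1&4\nu+6&2^6\\
F_4,\ E_6^\epsilon,\ E_8&0.0011&1&2^8\nu&\\
E_7&0.0011&4&2^7\nu&
\end{array}\]
For ${}^3D_4$ we used that the non-toral centralizers of semisimple elements $t\ne1$ have derived groups of type $A_1(q)$, $A_1(q^3)$, $A_1(q)A_1(q^3)$ or $A_2^\pm(q)$ \cite{DM}.

In type $A$, raising the rank by two multiplies the estimate for $\kappa(G)/|G|_2$ by at most $\frac94\cdot\frac7{24}<1$. In types $B$, $C$ and $D$, raising the rank by one multiplies it by at most $\frac52\cdot\frac7{24}<1$. So all larger ranks follow.

This leaves untwisted $D_4$, where $od^2\le48$, $|G|_2=64a^4$ and $\kappa(G)\le8\nu+40$. Evaluating \eqref{nu} on the $13$ classes of $W$ gives
\[\nu=(a^4+24a^3+104a^2+384a+192)/192.\]
It suffices to check $a=4$. Then $\nu=27$ and $48\cdot256\le64\cdot4^4$.

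\medskip\noindent\textbf{Case 7:} $p\nmid2q$ and $S$ is exceptional, but not a Suzuki or Ree group.

Some $d_i$ with $i\in I$ is divisible by $p$, since otherwise a torus contains a Sylow subgroup. This leaves the pairs in the next table. We have $y/a\le0.578$, $0.3$, $0.2$ for $p=3,5,7$, respectively. Again each row implies \eqref{adj}.
\[\begin{array}{l|c|c|c|c|c|c}
\text{type}&p&d_i\ (i\in I)&\rho\le&od^2\le&\kappa(G)\le&|G|_p\ge\\\hline
G_2,\ {}^3D_4&3&2,6&0.171&1&4\nu+6&3^3\\
F_4;\ E_6^\epsilon\ (\zeta=-\epsilon)&3&2,6,8,12&0.022&2&20\nu+17&3^6\\
E_6^\epsilon\ (\zeta=\epsilon)&3&\text{all}&0.0011&18&30\nu&\\
E_7,\ E_8&3&\text{all}&0.0015&2&2^8\nu&\\
E_6^\epsilon\ (\zeta=\epsilon)&5&\text{all}&0.0013&4&2^6\nu&\\
E_7,\ E_8\ (\zeta=\pm1)&5,7&\text{all}&0.0004&6&2^8\nu&\\
E_8\ (\zeta^2=-1)&5&8,12,20,24&0.0031&2&2^7\nu+38&5^5
\end{array}\]
In $F_4$ and $E_6$, the subdiagrams of the extended Dynkin diagram show that $u(t)\le20$ for non-isolated $t$. In the second row there is just one isolated class of non-trivial $3$-elements. It has type $A_2^2$ in $F_4$ and type $A_2^3$ in $E_6$. In the last row, the only isolated class of non-trivial $5$-elements has type $A_4^2$.

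\medskip\noindent\textbf{Case 8:} $S$ is a Suzuki or Ree group in characteristic different from $p$.

Then $p=3$ and $S={}^2F_4(q)$ with $q=2^f>2$. The $3'$-part of $\Out(S)\cong C_f$ centralizes the subgroup ${}^2F_4(2^{f_3})$, which has index prime to $3$. So we can take $o=1$.

Let $a:=(q+1)_3$, so that $|S|_3=3a^2$. By \cite{Shinoda,Malle2}, every $3$-element is conjugate into a subgroup $C_a\times C_a$, whose normalizer permutes the eight elements of order $3$ transitively. Moreover, $u(1)=21$ and $u(t)\le3$ for $t\ne1$. Hence $\kappa(S)\le21+3(a^2-1)/8\le3a^2$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
As noted after the proof of Theorem~B, we may assume that $N$ is a minimal normal subgroup and is not $p$-solvable. Then $N\cong S^n$ for a non-abelian simple group $S$. If $S$ has abelian Sylow $p$-subgroups, apply Proposition~\ref{abelian}. Otherwise apply Propositions~\ref{simple} and~\ref{reduction}.
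\end{proof}

\section{Consequences}

We begin with two applications of Theorem~B. They are independent of the classification and of \cite{BAW}.

\begin{Cor}\label{kGV}
Let $V$ be a finite faithful $\FF_pG$-module for an arbitrary finite group $G$. Then
\[k(GV)\le|V|\,k(B_0(G)).\]
In particular, $k(GV)\le|V|$ if $G$ is a $p'$-group, which is the theorem of \cite{GMRS}.
\end{Cor}
\begin{proof}
Since $V$ is a self-centralizing normal $p$-subgroup, $GV$ has only one block.
\end{proof}

\begin{Cor}
If $G$ has minimal order among the groups with a $p$-block violating \eqref{brauer}, then $\pO_p(G)=1$.
\end{Cor}
\begin{proof}
In Theorem~B, the defect groups of $\ol B$ have order at most $|D|/|Q|$ by \cite[Theorem~9.9]{Navarro}. So $\ol B$ violates \eqref{brauer} whenever $B$ does.
\end{proof}

The last two results use Theorem~A.

\begin{Cor}\label{principal}
For every finite group $G$ and every prime $p$ we have $k(B_0(G))\le|G|_p$. If equality holds for $G$, then it holds for every quotient of $G$.
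\end{Cor}
\begin{proof}
The first claim is Theorem~A with $N=G$. The second follows from
\[k(B_0(G))\le|N|_p\,k(B_0(G/N))\le|N|_p|G/N|_p.\qedhere\]
\end{proof}

Thompson asked whether the class number of a solvable group is at most the order of a nilpotent injector. Robinson asked the same for all groups whose Fitting subgroup is self-centralizing. Yan~\cite{Yan} proved this bound for such groups when they are $p$-solvable for every prime $p$ dividing the order of the Fitting subgroup. If the Fitting subgroup is a $p$-group, then the injectors are the Sylow $p$-subgroups, and we can drop the solvability hypothesis.

\begin{Cor}
If $\C_G(\pO_p(G))\le\pO_p(G)$, then $k(G)\le|G|_p$.
\end{Cor}
\begin{proof}
Such a group has only one $p$-block, so Corollary~\ref{principal} applies.
\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{Alperin} J.~L. Alperin, \emph{Isomorphic blocks}, J. Algebra 43 (1976).
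\bibitem{AKO} M. Aschbacher, R. Kessar and B. Oliver, \emph{Fusion systems in algebra and topology}, Cambridge University Press, 2011.
\bibitem{Brauer} R. Brauer, \emph{On $2$-blocks with dihedral defect groups}, Symposia Mathematica XIII, Academic Press, 1974.
\bibitem{BMM} M. Brou\'e, G. Malle and J. Michel, \emph{Generic blocks of finite reductive groups}, Ast\'erisque 212 (1993).
\bibitem{BM} M. Brou\'e and J. Michel, \emph{Blocs et s\'eries de Lusztig dans un groupe r\'eductif fini}, J. Reine Angew. Math. 395 (1989).
\bibitem{CE} M. Cabanes and M. Enguehard, \emph{On unipotent blocks and their ordinary characters}, Invent. Math. 117 (1994).
\bibitem{Carter} R.~W. Carter, \emph{Finite groups of Lie type}, Wiley, 1985.
\bibitem{Atlas} J.~H. Conway, R.~T. Curtis, S.~P. Norton, R.~A. Parker and R.~A. Wilson, \emph{Atlas of finite groups}, Oxford University Press, 1985.
\bibitem{Deligne} P. Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, Springer, 1977.
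\bibitem{DL} P. Deligne and G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).
\bibitem{DM} D.~I. Deriziotis and G.~O. Michler, \emph{Character table and blocks of finite simple triality groups ${}^3D_4(q)$}, Trans. Amer. Math. Soc. 303 (1987).
\bibitem{FG} J. Fulman and R. Guralnick, \emph{Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements}, Trans. Amer. Math. Soc. 364 (2012).
\bibitem{Geck} M. Geck, \emph{Basic sets of Brauer characters of finite groups of Lie type II}, J. London Math. Soc. 47 (1993).
\bibitem{GMRS} D. Gluck, K. Magaard, U. Riese and P. Schmid, \emph{The solution of the $k(GV)$-problem}, J. Algebra 279 (2004).
\bibitem{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The classification of the finite simple groups, Number 3}, Amer. Math. Soc., 1998.
\bibitem{Gow} R. Gow, \emph{On the number of characters in a block and the $k(GV)$ problem for self-dual $V$}, J. London Math. Soc. 48 (1993).
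\bibitem{Green} J.~A. Green, \emph{The characters of the finite general linear groups}, Trans. Amer. Math. Soc. 80 (1955).
\bibitem{Knorr} R. Kn\"orr, \emph{On the number of characters in a $p$-block of a $p$-solvable group}, Illinois J. Math. 28 (1984).
\bibitem{Kondo} T. Kondo, \emph{On Gaussian sums attached to the general linear groups over finite fields}, J. Math. Soc. Japan 15 (1963).
\bibitem{LT} G.~I. Lehrer and D.~E. Taylor, \emph{Unitary reflection groups}, Cambridge University Press, 2009.
\bibitem{LP} M.~W. Liebeck and L. Pyber, \emph{Upper bounds for the number of conjugacy classes of a finite group}, J. Algebra 198 (1997).
\bibitem{Malle2} G. Malle, \emph{Die unipotenten Charaktere von ${}^2F_4(q^2)$}, Comm. Algebra 18 (1990).
\bibitem{Malle} G. Malle, \emph{On a minimal counterexample to Brauer's $k(B)$-conjecture}, arXiv:1709.05068.
\bibitem{Nagao} H. Nagao, \emph{On a conjecture of Brauer for $p$-solvable groups}, J. Math. Osaka City Univ. 13 (1962).
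\bibitem{Navarro} G. Navarro, \emph{Characters and blocks of finite groups}, Cambridge University Press, 1998.
\bibitem{Navarro2} G. Navarro, \emph{Character theory and the McKay conjecture}, Cambridge University Press, 2018.
\bibitem{Olsson} J.~B. Olsson, \emph{On the number of characters in blocks of finite general linear, unitary and symmetric groups}, Math. Z. 186 (1984).
\bibitem{BAW} OpenAI, \emph{The blockwise Alperin weight conjecture}, preprint, September 23, 2026, \texttt{github.com/openai/math}.
\bibitem{RT} G.~R. Robinson and J.~G. Thompson, \emph{On Brauer's $k(B)$-problem}, J. Algebra 184 (1996).
\bibitem{Refine} B. Sambale, \emph{Refinements of the orthogonality relations for blocks}, arXiv:1511.06534.
\bibitem{Sambale} B. Sambale, \emph{Bounding the number of characters in a block of a finite group}, arXiv:1807.08238.
\bibitem{Shinoda} K. Shinoda, \emph{The conjugacy classes of the finite Ree groups of type $(F_4)$}, J. Fac. Sci. Univ. Tokyo 22 (1975).
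\bibitem{SS} T.~A. Springer and R. Steinberg, \emph{Conjugacy classes}, in: Lecture Notes in Math. 131, Springer, 1970.
\bibitem{Yan} Q. Yan, \emph{An answer to Thompson's question on nilpotent injectors and conjugacy classes}, arXiv:2612.03674.
\end{thebibliography}}

\end{document}
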